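\documentclass[10pt,a4paper]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\DeclareMathOperator{\diam}{diam}

\title[M\"obius energy and crossing number]{Sharp asymptotics of the M\"obius energy of knots\\ in terms of the crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically how much M\"obius energy a knot type with $n$ crossings can require:
the answer is $4\pi n\log n+O(n(\log\log n)^2)$.
The upper bound is obtained by uniformizing a diagram, so that the energy integrand
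becomes essentially the absolute value of a holomorphic 2-form.
We show that the constant $4\pi$ is optimal by finding the leading term of the minimum energy
for an explicit family of prime alternating knots.
The main tool is an entropy inequality, which says that a curve cannot save energy
by bending at its crossings.
\end{abstract}

\maketitle

\section*{Introduction}

The M\"obius energy $E$ was defined by O'Hara \cite{OHara-91} as a regularized self-interaction
of a curve under the $r^{-2}$-potential.
Its infimum $E[K]$ over a knot type is a knot invariant.
Freedman, He, and Wang \cite{FHW} proved that the infimum is attained for prime knots,
and that it is at least $2\pi n+4$ if the crossing number is $n$.
Its actual values have remained inaccessible:
the survey \cite{OHara-08} records that none had been derived theoretically for a nontrivial knot.

It is natural to ask how large $E[K]$ can be for a given $n$.
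Hoidn, Kusner, and Stasiak \cite{HKS} studied this question numerically,
and their data for up to nine crossings suggested a power law with exponent $7/5$;
see Klotz \cite{Klotz} for related experiments on chainmail links.
The best published upper bound that we know is $O(n^{4/3}(\log n)^{20/3})$.
It follows from the comparison with ropelength by Rawdon--Simon \cite{RS}
and the ropelength estimate of Diao--Ernst--Por--Ziegler \cite{DEPZ}.

In this paper, we answer the question with the exact constant.
The maximum of $E[K]$ over knot types with at most $n$ crossings is
\[
	4\pi n\log n+O\bigl(n(\log\log n)^2\bigr).
\]
The leading term is the energy of a flat square weave.
For a family of prime alternating knots modeled on this weave,
we prove that no embedding does better to leading order.
Their minimum energies are therefore determined up to a factor tending to $1$.

Related ideas appear in the work of Matsumoto and O'Hara \cite{MO} on Legendrian knots in the Heisenberg group.
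They define an energy as a Mellin transform of the distribution of interpoint distances,
compute its potential as a length after inversion,
and identify its integrand with the absolute value of a complex 2-form $d_pd_q\log\rho$.
In Euclidean space these descriptions go back to Brylinski \cite{Brylinski}, to \cite{FHW} and Doyle--Schramm,
and to Langevin--O'Hara \cite{LO}, respectively.
Each has a counterpart in our argument.
The 2-form appears in the upper bound, inversion controls the intersections of a knot with cubes,
and the distance distribution lets us collect the lower bound one scale at a time.

Two difficulties arise because no constant factor may be lost.
First, two strands can reduce their interaction by a factor $2/\pi$ if they turn away from each other
where they meet. We show that this saving is paid for by an increase in the number of scales.
The estimate is related to the exponential square estimates of Bishop--Jones \cite{BJ},
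but its numerical constant matters.
Second, an arbitrary embedding does not come with the crossings of the standard diagram marked on it.
We recover almost all of them by cutting space into cubes and compressing their boundaries.
Cutting a knot by boxes is an idea of Pardon \cite{Pardon},
the passage from spheres with few punctures to essential ones is in the spirit of \cite{MPSS},
and the resulting spheres are controlled by the theory of Menasco \cite{Menasco}.

The plan of the paper is as follows.
We state the result and decompose the energy by scales in \S\ref{sec:energy}.
The upper bound is proved in \S\ref{sec:upper}, and the entropy inequality in \S\ref{sec:crossing}.
The extremal knots are introduced in \S\ref{sec:woven}, their crossings are located in \S\ref{sec:locate},
and \S\ref{sec:lower} completes the proof of the lower bound.

\section{The energy and the distribution of interpoint distances}
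\label{sec:energy}

All knots and links are smooth and lie in $\R^3\subset S^3$.
We write $dp$ for the arc-length measure, $\abs{A}$ for the length of $A\subset K$,
and $d_K$ for the arc-length distance, which is infinite between different components.
We use the normalization
\[
	E(K)=\iint_{K\times K}\left(\frac1{\abs{p-q}^2}-\frac1{d_K(p,q)^2}\right)dp\,dq
\]
of \cite{FHW}. The integrand is non-negative, and $E(K)\ge4$.
Let $\mathcal{E}(n)$ be the maximum of $E[K]$ over the knot types with crossing number at most $n$.

\begin{thm}
\label{thm:main}
There is a constant $C$ such that, for all sufficiently large $n$,
\[
	-Cn\log\log n\le\mathcal{E}(n)-4\pi n\log n\le Cn(\log\log n)^2 .
\]
The same holds if the maximum is taken over prime alternating knots, or over all non-split links.
\end{thm}

This is the combination of Theorems \ref{thm:upper} and \ref{thm:lower} below.
Throughout the paper, $n$ is large and $\ell=\log n$.
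The positive constants $c$, $C$, and those implicit in $O(\cdot)$ are absolute.

We measure the distribution of distances with the Gaussian $G_r(t)=r^{-2}e^{-t^2/2r^2}$.
Since $t^{-2}=\int_0^\infty G_r(t)\,dr/r$, we have
\begin{equation}
\label{eq:mellin}
	E(K)=\int_0^\infty e(r)\,\frac{dr}r,\qquad
	e(r)=\iint_{K\times K}\bigl(G_r(\abs{p-q})-G_r(d_K(p,q))\bigr)\,dp\,dq.
\end{equation}
The last integrand is again non-negative, and
\begin{equation}
\label{eq:counterterm}
	\int_KG_r(d_K(p,q))\,dq\le\sqrt{2\pi}/r .
\end{equation}
For $A$, $B\subset K$, put $\langle A,B\rangle_r=\iint_{A\times B}G_r(\abs{p-q})\,dp\,dq$.
The Gaussian kernel is positive definite, so
$\langle A,A\rangle_r+\langle B,B\rangle_r\ge2\langle A,B\rangle_r$.
If $\abs{A\cap B}=0$, restricting the integral for $e(r)$ to $(A\cup B)^2$ therefore gives
\begin{equation}
\label{eq:doubling}
	e(r)\ge4\langle A,B\rangle_r-\sqrt{2\pi}\,\abs{A\cup B}/r .
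\end{equation}

Given a knot $K$, fix a power of two $s_0>100\abs{K}$.
A \emph{dyadic system} is the image, under a rigid motion, of the family of closed dyadic cubes of side at most $s_0$.
The \emph{density} of a cube $Q$ of side $s$ is $\theta(Q)=\abs{K\cap3Q}/s$,
where $3Q$ is the concentric cube of side $3s$.

\begin{lem}
\label{lem:density}
There is an absolute constant $\theta_0$ such that, in every dyadic system,
\[
	\sum_{\theta(Q)\ge\theta_0}\theta(Q)^2\le CE(K).
\]
Moreover, $\abs{K}\le C\sqrt{E(K)}\diam K$.
\end{lem}

\begin{proof}
Let $Q$ have side $s$, and let $s\le r\le2s$.
By \eqref{eq:counterterm}, the contribution of $(K\cap3Q)^2$ to $e(r)$ is at least
$c\theta(Q)^2-\sqrt{2\pi}\,\theta(Q)$.
This is at least $c\theta(Q)^2/2$ when $\theta(Q)$ is large.
For fixed $s$ the cubes $3Q$ have bounded overlap, so the first claim follows from \eqref{eq:mellin}.
For the second, apply the same estimate to one cube of side $\diam K$ containing $K$.
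\end{proof}

\begin{lem}
\label{lem:system}
There is a dyadic system with the following properties.
One of its cubes contains $K$, the knot is transverse to all faces and misses all edges,
and for every $\mu\ge12$ at most $CE(K)/\mu^2$ cubes $Q$ satisfy $\#(K\cap\partial Q)>\mu$.
\end{lem}

\begin{proof}
Let $\alpha_p$ and $\alpha_q$ be the angles that the chord $pq$ makes with $K$ at $p$ and $q$.
Under the inversion centered at $p$, the length element of $K$ becomes $dq/\abs{p-q}^2$,
and its radial part is $\abs{\cos\alpha_q}\,dq/\abs{p-q}^2$.
The integral of the radial part over $\{d_K(p,q)\ge\varepsilon\}$ is the total variation of $1/\abs{p-q}$,
which is at least $2/\varepsilon-4/\diam K$.
The integral of $d_K(p,q)^{-2}$ over this set is at most $2/\varepsilon$. Hence
\[
	\iint\frac{\sin\alpha_p\sin\alpha_q}{\abs{p-q}^2}\,dp\,dq
	\le2\iint\frac{1-\abs{\cos\alpha_q}}{\abs{p-q}^2}\,dp\,dq
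	\le2E(K)+\frac{8\abs{K}}{\diam K}\le CE(K).
\]
(The left-hand side is the symmetric energy used in \cite{BS}.)

Give the planes $P=\{x\cdot\omega=t\}$ the measure $dP=dt\,d\omega$, where $\omega\in S^2$.
Let $v_p$ be the unit tangent at $p$. For $f\ge0$, the area formula gives
\[
	\int\sum_{p\ne q\in K\cap P}f(p,q)\,dP
	=\iint\frac{f(p,q)}{\abs{p-q}}
	\int_{\omega\perp p-q}\abs{\omega\cdot v_p}\abs{\omega\cdot v_q}\,d\omega\,dp\,dq,
\]
and the innermost integral is at most $2\pi\sin\alpha_p\sin\alpha_q$.

Now choose the rotation, and the translation modulo $s_0$, uniformly at random.
The planes carrying the faces of side $s$ have intensity $Cs^{-1}dP$,
and two points on such a face satisfy $\abs{p-q}\le2s$.
Let $m_f$ be the number of points of $K$ on a face $f$.
Summing over dyadic $s$, we find that $\sum_fm_f(m_f-1)$ has expectation at most $CE(K)$.
The general position conditions hold almost surely, and $K$ lies in one cube with probability greater than $1/2$.
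By Markov's inequality, some such system has $\sum_fm_f(m_f-1)\le CE(K)$.
A cube with $\#(K\cap\partial Q)>\mu$ has a face with $m_f>\mu/6$, and the lemma follows.
\end{proof}

\section{The infinitesimal cross ratio and the upper bound}
\label{sec:upper}

If $\varphi$ is a univalent function, the pullback of the infinitesimal cross ratio of the plane
is the holomorphic 2-form
\[
	\Omega=d_zd_w\log(\varphi(z)-\varphi(w))
	=\frac{\varphi'(z)\varphi'(w)}{(\varphi(z)-\varphi(w))^2}\,dz\wedge dw .
\]
Since $\abs{\varphi'}^2$ is the Jacobian of $\varphi$, averages of $\abs{\Omega}$ can be estimated by areas.
This leads to the following result.

\begin{thm}
\label{thm:upper}
Every knot or non-split link with crossing number $n$ has a representative of energy at most
$4\pi n\ell+Cn(\log\ell)^2$.
\end{thm}

\begin{proof}
A minimal diagram is connected, and none of its edges joins a crossing to itself.
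The dual cell decomposition of the sphere has one quadrilateral for each crossing.
Make each quadrilateral a unit square, so that the diagram is the union of the midlines.
The result is a flat sphere $S$ with cone points.
Let $\varphi\colon S\to\mathbb{C}\cup\{\infty\}$ be a uniformization sending a vertex to $\infty$,
and let $\rho=\abs{\varphi'}$, computed in flat coordinates.

Put $\eta=1/\ell$ and orient the link.
For $\abs{t}\le\frac12-\eta$, let $D_t$ be the diagram obtained by moving every strand a distance $t$ to its left,
and write $\tau=\frac12-\abs{t}$.
Then $D_t$ has length $2$ in each square, and consecutive crossings are at least $2\tau$ apart.
Two squares with a common side form an embedded open rectangle.
Thus each $z\in D_t$ is the center of an embedded flat disc $B(z,\tau)$.
By Koebe's theorems,
\begin{equation}
\label{eq:koebe}
	\abs{\varphi''(z)}\le4\rho(z)/\tau,\qquad\abs{\varphi'''(z)}\le C\rho(z)/\tau^2,
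\end{equation}
and $\varphi/\rho(z)$ is $C$-bi-Lipschitz on $B(z,\tau/2)$.

Choose a smooth function $\chi$ on the strands, equal to $1$ within distance $\tau/2$ of each overcrossing
and to $-1$ within distance $\tau/2$ of each undercrossing, with $\abs{\chi^{(j)}}\le C\tau^{-j}$ for $0\le j\le2$.
The map $(\varphi,\eta\tau\chi\rho)$ defines a link $K_t\subset\mathbb{C}\times\R$ of the given type.
Its speed is $(1+O(\eta))\rho$, and its curvature is $O(1/(\tau\rho))$.
We estimate the average of $E(K_t)$ over $t$.

Call $z$, $w\in D_t$ \emph{near} if their distance in $S$ is less than $\tau/4$, and \emph{far} otherwise.
For near points on the same segment, the curvature and bi-Lipschitz bounds show that the regularized integrand
is $O(\tau^{-2})$ in flat parameters. These pairs contribute $O(n/\tau)$.
Other near points lie on the two strands of a crossing, at distances $s$, $s'<\tau/4$ from it.
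There the integrand is at most $C/(s^2+s'^2+\eta^2\tau^2)$, so they contribute $O(n\log\ell)$.

The far pairs contribute at most $1+O(\eta)$ times the integral of
$\abs{\Omega}=\rho(z)\rho(w)\Delta^{-2}dz\,dw$.
Here $\Delta=\abs{\varphi(z)-\varphi(w)}$, and $dz$, $dw$ now denote flat length.
The one-quarter theorem gives $\Delta\ge\frac{\tau}{16}\max(\rho(z),\rho(w))$. For fixed $z$ we claim that
\begin{equation}
\label{eq:area}
	\int_{w\text{ far},\ \Delta\le R}\rho(w)^2\,dw\le CR^2/\tau .
\end{equation}
Indeed, $\varphi(B(w,\tau/4))$ has area at least $c\tau^2\rho(w)^2$ and lies within distance $CR$ of $\varphi(z)$.
Moreover, a given point of $S$ belongs to $B(w,\tau/4)$ only for a set of $w$ of length $O(\tau)$.

By \eqref{eq:area} and the Cauchy--Schwarz inequality,
\[
	\int_{w\text{ far},\ \Delta\ge\sqrt n\rho(z)}\frac{\rho(z)\rho(w)}{\Delta^2}\,dw
	\le\rho(z)\sqrt{2n}\left(\frac C{\tau n\rho(z)^2}\right)^{1/2}\le\frac C{\sqrt\tau}.
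\]
The same holds with $z$ and $w$ exchanged.
The remaining far pairs form a symmetric set, so on them we may replace $\rho(z)\rho(w)$ by $\rho(w)^2$.
Those with $\Delta\le\ell^5\rho(z)$ fall into $O(\log\ell)$ dyadic ranges of $\Delta/\rho(z)$,
and contribute $O(n\tau^{-1}\log\ell)$ by \eqref{eq:area}.
The average of $1/\tau$ is $O(\log\ell)$.
Hence all the terms considered so far have average $O(n(\log\ell)^2)$.

It remains to treat the range $\ell^5\rho(z)\le\Delta\le\sqrt n\rho(z)$.
Join $z$ to the center $z_0$ of its square, first perpendicularly to its strand and then along the midline.
Integrating \eqref{eq:koebe} shows that $\rho$ stays within a factor $C\ell^4$ of $\rho(z)$ along this path.
Consequently $\abs{\varphi(w)-\varphi(z_0)}=(1+O(\eta))\Delta$, and $\varphi(w)$ lies in the annulus
\[
	\mathcal{A}=\{\zeta\mid\rho(z_0)\le\abs{\zeta-\varphi(z_0)}\le\ell^5\sqrt n\,\rho(z_0)\},
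\]
which does not depend on $t$.
The average of the length measures of the $D_t$ is at most $2/(1-2\eta)$ times the area measure of $S$.
Thus the points $z$ of one square contribute on average at most
\[
	(1+O(\eta))\cdot2\cdot2\int_{\mathcal{A}}\frac{d\mathrm{Area}(\zeta)}{\abs{\zeta-\varphi(z_0)}^2}
	=(1+O(\eta))\,8\pi\log(\ell^5\sqrt n)=4\pi\ell+O(\log\ell).
\]
Summing over the $n$ squares completes the proof.
\end{proof}

\section{The energy of a crossing and an entropy inequality}
\label{sec:crossing}

Two perpendicular lines $A$, $B$ through a point satisfy $\langle A,B\rangle_r=2\pi$ for every $r$.
In this section, we estimate how much smaller this quantity can be for curves.

Let $\gamma\colon\R\to K$ be a periodic arc-length parametrization of a knot,
and let $Z$, $Z'$ be independent standard Gaussian variables. We measure the bending at $x$ on the scale $r$ by
\[
	\beta(x,r)=r^{-1}\abs{\Ex\gamma(x+rZ)-\gamma(x)} .
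\]
Note that $\beta^2\le(\Ex\abs{Z})^2=2/\pi$. We put $T=2\sqrt{\log\ell}$.

\begin{lem}
\label{lem:crossing}
Suppose that $\abs{\gamma(x)-\gamma(y)}\le2r/\ell$ and $2Tr<\abs{K}$.
Then the arcs $A=\gamma([x-Tr,x+Tr])$ and $B=\gamma([y-Tr,y+Tr])$ satisfy
\[
	\langle A,B\rangle_r\ge(\pi-C/\ell)\bigl(2-\beta(x,r)^2-\beta(y,r)^2\bigr).
\]
\end{lem}

\begin{proof}
Let $\xi=r^{-1}(\gamma(x+rZ)-\gamma(y+rZ'))$.
Since $\gamma$ is 1-Lipschitz and $Z$, $Z'$ are independent,
\[
	\Ex\abs{\xi}^2\le2+2\beta(x,r)\beta(y,r)+C/\ell\le2+\beta(x,r)^2+\beta(y,r)^2+C/\ell .
\]
Let $I$ be the indicator of $\{\abs{Z},\abs{Z'}\le T\}$. Using $e^u\ge1+u$, we obtain
\[
	\langle A,B\rangle_r
	=2\pi\,\Ex\Bigl[I\exp\tfrac12\bigl(Z^2+Z'^2-\abs{\xi}^2\bigr)\Bigr]
	\ge4\pi-CTe^{-T^2/2}-\pi\,\Ex\abs{\xi}^2 .
\]
The claim follows because $Te^{-T^2/2}\le1/\ell$ and $\beta^2\le2/\pi<1$.
\end{proof}

\begin{dfn}
For $0<\delta\le R$, the \emph{depth} of $x$ between the scales $\delta$ and $R$ is
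\[
	D(x;\delta,R)=\int_\delta^R\bigl(1-\beta(x,r)^2\bigr)\frac{dr}r .
\]
\end{dfn}

Clearly,
\begin{equation}
\label{eq:depth}
	(1-2/\pi)\log(R/\delta)\le D(x;\delta,R)\le\log(R/\delta).
\end{equation}
The next proposition shows that, when many points are considered together,
the factor $1-2/\pi$ causes no loss.

\begin{prop}
\label{prop:entropy}
Let $X$ be a non-empty $\delta$-separated subset of an interval of length $R\ge\delta$. Then
\[
	\frac1{\#X}\sum_{x\in X}D(x;\delta,R)\ge\log\#X-C .
\]
In particular, if all these depths are at most $\lambda$, then $\#X\le Ce^\lambda$.
\end{prop}

\begin{proof}
We add a correction term to de Bruijn's identity for the entropy along the heat flow.
Let $f_r$ be the probability density of $x+rZ$, with $x$ uniformly distributed in $X$,
and let $u_r(s)=\Ex\gamma'(s+rZ)$.
Both satisfy the equation $\partial_r=r\partial_s^2$, and $\abs{u_r}\le1$.

The function $w(u)=\cos(\sqrt2\abs{u})$ is smooth.
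It is positive on the closed unit ball because $\sqrt2<\pi/2$.
The eigenvalues of $-\nabla^2w/w$ are $2$ and $\sqrt2\tan(\sqrt2\abs{u})/\abs{u}\ge2$. Put
\[
	\Phi(r)=\int_\R f_r\log\frac{w(u_r)}{f_r}\,ds .
\]
Integration by parts, with primes denoting $\partial_s$, gives
\begin{equation}
\label{eq:monotone}
	\frac{d\Phi}{dr}
	=r\int_\R f_r\left[\left(\frac{f_r'}{f_r}-\frac{\nabla w\cdot u_r'}w\right)^2
	-\frac{\nabla^2w(u_r',u_r')}w\right]ds
	\ge2r\int_\R f_r\abs{u_r'}^2\,ds .
\end{equation}
The variance of $f_R$ is at most $2R^2$, so $\Phi(R)\le\log R+C$.
By the separation of $X$ we have $f_\delta\le C/(\delta\#X)$, so $\Phi(\delta)\ge\log(\delta\#X)-C$.

Let $a(x,r)=r\abs{u_r'(x)}=\abs{\Ex[Z\gamma'(x+rZ)]}\le1$.
Since $u_{\sqrt2r}'(x)=\Ex u_r'(x+rZ)$, Jensen's inequality and \eqref{eq:monotone} show that
the average of $a(x,\sqrt2r)^2$ over $X$ is at most $r\,d\Phi/dr$. Therefore
\begin{equation}
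\label{eq:square}
	\frac1{\#X}\sum_{x\in X}\int_\delta^Ra(x,r)^2\,\frac{dr}r\le\log\frac R\delta-\log\#X+C .
\end{equation}
Finally, $\partial_r\Ex\gamma(x+rZ)=ru_r'(x)$ implies $\beta(x,r)^2\le r^{-1}\int_0^ra(x,t)^2\,dt$, and hence
\[
	\int_\delta^R\beta(x,r)^2\,\frac{dr}r
	\le\int_0^R\frac{a(x,t)^2}{\max(t,\delta)}\,dt
	\le1+\int_\delta^Ra(x,t)^2\,\frac{dt}t .
\]
Together with \eqref{eq:square}, this proves the proposition.
\end{proof}

\section{Woven knots}
\label{sec:woven}

Let $k=\lceil\ell^2\rceil$, and let $N$ be the largest multiple of $k$ with $2N^2(1+2/k)\le n$.
In the rectangle
\[
	\Pi=[\tfrac12,N-\tfrac12]\times[\tfrac12,N+\tfrac12],
\]
the lines $x\pm y\in\mathbb{Z}+\frac12$ form a single closed billiard path, because $N-1$ and $N$ are coprime.
The reflection points divide it into $O(N)$ segments, which we call \emph{threads}.
A thread is \emph{red} if its slope is $1$, and \emph{blue} otherwise.
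The double points of the path are called \emph{sites}, and there are $n(1-O(1/\ell))$ of them.
Each site lies on one red and one blue thread, and is determined by this pair.
The lines $x\in k\mathbb{Z}+\frac12$ and $y\in k\mathbb{Z}+\frac12$, which we call \emph{seams},
divide $\Pi$ into $(N/k)^2$ \emph{blocks}.
The two horizontal sides of $\Pi$ lie on seams.

\begin{dfn}
Round off the reflections, and replace each site on a seam by a twist of three crossings
whose axis runs along the seam.
The \emph{woven knot} $W_n$ is the alternating knot with this projection.
\end{dfn}

The diagram has at most $n$ crossings.
Its checkerboard graph is the $(N-1)\times N$ grid graph, with the edges between different blocks tripled.
This graph is 2-connected, so $W_n$ is a nontrivial prime knot by \cite{Menasco}.
We place $W_n$ in $\Pi$, except that near each crossing its two strands run over the upper and lower hemispheres
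of a small ball, called a \emph{bubble}.
For $Y\subset\Pi$, let $Y^*$ be the union of $Y$ and the bubbles that it meets.

The twists serve to produce colorings. For a knot $K$ and a compact region $M\subset S^3$, put
\[
	h(M)=\dim H^1(M\setminus K;\mathbb{F}_3),
\]
with twisted coefficients: a loop acts by $-1$ if its linking number with $K$ is odd.
For $K=W_n$ and $M=S^3$, this cohomology is the space of Fox 3-colorings modulo constants.
If $Y\subset\Pi$ is a connected region, a class vanishes on a regular neighborhood of $Y^*$
exactly when the coloring is constant over $Y$.
Three half-twists act trivially on pairs of colors.
Thus each block has a coloring that equals $1$ in it and $0$ in the other blocks, away from the twists.
In particular,
\begin{equation}
\label{eq:colorings}
	h(S^3)\ge(N/k)^2-1 .
\end{equation}

Next, let $F$ be a disjoint union of spheres transverse to a knot $K$. The points of $F\cap K$ are its \emph{punctures}.
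Consider discs $D$ with $D\cap F=\partial D$.
We call $D$ \emph{compressing} if it misses $K$ and $\partial D$ has punctures on both sides in its sphere.
We call $D$ \emph{meridional} if it meets $K$ once, transversely, and $\partial D$ has more than one puncture on both sides.
We say that $F$ is \emph{essential} if it has no disc of either kind and each component has at least four punctures.

Let $S_\pm$ be the projection sphere with the equatorial disc of each bubble replaced by the upper or lower hemisphere.
We use the following result of Menasco \cite[Lemmas 1 and 2]{Menasco} for prime alternating diagrams.
An essential $F$ can be isotoped, preserving the knot, into \emph{standard position}, in which
\begin{itemize}
\item $F$ meets the bubbles in saddle-shaped discs without punctures;
\item the parts of $F$ above $S_+$ and below $S_-$ are discs;
\item every loop of $F\cap S_\pm$ contains a puncture.
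\end{itemize}
The proof consists of innermost loop and outermost arc arguments, and does not require $F$ to be connected.
The \emph{trace} of a component is the projection of its intersection with $\Pi^*$.
We push the arcs lying in the unbounded region of the diagram off $\Pi$, except near their ends.

We shall twice use the following observation.
Replacing two intersecting coordinate rectangles by the smallest one containing both does not increase the total perimeter.
Hence any $j$ unit squares in $\Pi$ can be \emph{merged} into disjoint rectangles of total perimeter $O(j)$.

\begin{lem}
\label{lem:spheres}
Let $F$ be essential for $W_n$ and in standard position, and let $\Sigma$ be a component with $m$ punctures.
Then the trace of $\Sigma$ is covered by $O(m)$ unit squares, and $m\ge ck$.
\end{lem}

\begin{proof}
Each puncture lies on two loops, so $\Sigma$ has at most $2m$ loops.
Its Euler characteristic $2$ is the number of loops minus the number of saddles.
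Hence there are fewer than $2m$ saddles, and $O(m)$ arcs in the regions of the diagram.
The bounded regions have bounded diameter, which proves the first claim.

Suppose that $m<ck$ with $c$ small. Merge the squares into rectangles, all of which have sides less than $k-2$.
We claim that the tangle over each rectangle is trivial,
that is, homeomorphic to a ball with parallel straight arcs.
The rectangle meets at most one horizontal seam, and away from it the strands are monotone in $y$.
The two upper ends of the highest crossing above this seam therefore run to the boundary without further crossings,
and the crossing can be untwisted.
In this way we remove all crossings above the seam, and similarly all those below it.
(If there is no seam, we remove them all from above.)
Only separate twists and arcs remain, and the claim follows.

The union of the loops and saddles of $\Sigma$ is connected.
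So either there is just one rectangle, lying in the interior of $\Pi$, or all the rectangles meet $\partial\Pi$.
Let $Y$ be the complement of the rectangles in the projection sphere in the first case, and in $\Pi$ in the second.
Then $Y$ is a disc, and $\Sigma$ misses $Y$ and its bubbles.
The complement of a thin neighborhood of these is a ball that contains $\Sigma$ and meets $W_n$ in a trivial tangle.
Being incompressible, $\Sigma$ can be isotoped off a system of discs separating the arcs of this tangle.
It then lies in a ball with one unknotted arc, whose complement has cyclic fundamental group.
This is impossible, since the non-abelian group $\pi_1(\Sigma\setminus W_n)$ injects into the knot group.
\end{proof}

\section{Locating the crossings in an arbitrary representative}
\label{sec:locate}

From now on, $K$ is a knot of type $W_n$ with $E(K)\le4\pi n\ell$.
We fix a dyadic system as in Lemma \ref{lem:system}, and put $\mu=\ell^6$.
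A homeomorphism $(S^3,K)\cong(S^3,W_n)$ divides $K$ into threads.
The division depends strongly on the homeomorphism, and the purpose of this section is to choose it well.

\begin{prop}
\label{prop:locate}
There are a division of $K$ into threads and a family of $O(n\ell/\mu^2)$ dyadic cubes with disjoint interiors,
called \emph{leaves}, with the following property.
To all but $O(n/\ell)$ sites $\sigma$ one can assign a leaf $Q_\sigma$ that meets both threads of $\sigma$,
in such a way that each leaf is assigned to $O(\mu^2)$ sites.
\end{prop}

\begin{proof}
\emph{Step 1: the leaves.}
Call a cube $Q$ \emph{light} if $\#(K\cap\partial Q)\le\mu$,
and call a region $M$ \emph{large} if $h(M)>\frac23h(S^3)$.
Let $Q^c$ be the closure of $S^3\setminus Q$. For a light cube, the Mayer--Vietoris sequence gives
\[
	h(Q)+h(Q^c)\le h(S^3)+\mu .
\]
By \eqref{eq:colorings}, $Q$ and $Q^c$ are not both large.
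A sufficiently small cube lies in a ball meeting $K$ in at most one unknotted arc,
and then $h(Q^c)\ge h(S^3)$.
On the other hand, the cube containing $K$ is light and large.
Hence there is a light large cube $Q_0$ of least side.

Subdivide $Q_0$ into eight cubes, and continue to subdivide every resulting cube that is not light.
By Lemma \ref{lem:system} the process ends, and we take the final cubes as the leaves.
The leaves and $Q_0^c$ will be called \emph{pieces}. Their number is
\[
	P=O(n\ell/\mu^2).
\]
No piece is large, and the boundary of each has at most $\mu$ punctures.

Shrink each piece $Q$ slightly to a ball $M_Q$ in its interior.
Let $M_0$ be the closure of the complement of these balls, and let $F=\partial M_0$.
The union of the faces of the leaves is a 2-complex with $O(P)$ cells,
and $M_0\setminus K$ is homotopy equivalent to this complex with at most $P\mu$ points removed.
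Therefore $h(M_0)=O(P\mu)$.

\emph{Step 2: surgery.}
Surgery on $\partial M_Q$ along a disc transfers a thin neighborhood of the disc from $M_Q$ to $M_0$, or from $M_0$ to $M_Q$.
We keep the same names for the modified regions, and for $F$.
By the Mayer--Vietoris sequence, one surgery along a compressing or meridional disc changes
$h(M_Q)$ and $h(M_0)$ by $O(1)$.

First perform surgeries along compressing discs as long as possible.
Each divides a set of punctures into two non-empty parts, so there are at most $\mu$ of them for each piece.
Then perform surgeries along meridional discs as long as possible.
Each of these replaces a sphere with $m$ punctures by spheres with $m'$, $m''\ge4$ punctures, where
\begin{equation}
\label{eq:euler}
	(m'-2)+(m''-2)=m-2 .
\end{equation}
So this process also ends.

The second process creates no compressing disc.
Indeed, the surface before a meridional surgery is recovered by attaching a thin tube along $K$, which misses any such disc.
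The boundary of the disc then bounds an unpunctured disc in the old surface.
The latter disc cannot contain the tube, whose core is a meridian, so it lies in the new surface, a contradiction.

Since $K$ is prime and nontrivial, each component with at most two punctures bounds a ball meeting $K$ in at most one unknotted arc,
and these balls are nested or disjoint.
As in Lemma \ref{lem:spheres}, they contain no component with more punctures.
They can thus be shrunk, and moved off any given disc, without moving the other components.
In particular, the other components form an essential union.
Choose a homeomorphism $(S^3,K)\cong(S^3,W_n)$ that puts this union in standard position and makes the above balls small.
This defines the threads of $K$.

By \eqref{eq:euler} and Lemma \ref{lem:spheres}, there were only $O(\mu/k)$ meridional surgeries for each piece.
Hence $\partial M_Q$ has $O(\mu)$ components and punctures, and its trace is covered by $O(\mu)$ unit squares. Moreover,
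\begin{equation}
\label{eq:h}
	h(M_Q)\le\tfrac23h(S^3)+O(\mu),\qquad h(M_0)=O(P\mu).
\end{equation}
Call an arc of $K\cap M_Q$ \emph{foreign} if it is not contained in the original piece $Q$.
Surgery along a compressing disc does not change $K\cap M_Q$.
Surgery along a meridional disc either cuts one arc in two or adds one arc.
Thus each $M_Q$ has $O(\mu/k)$ foreign arcs.

\emph{Step 3: counting sites.}
Fix a piece $Q$. Merge the squares covering the trace of $\partial M_Q$ into disjoint rectangles of total perimeter $O(\mu)$,
and let $Y$ be their complement in $\Pi$.
The set $Y^*$ is connected and misses $\partial M_Q$.
The colorings that are constant over $Y$ form a space of dimension $O(\mu^2)$.
So $Y^*\subset M_Q$ would imply $h(M_Q)\ge h(S^3)-O(\mu^2)$, contrary to \eqref{eq:colorings} and \eqref{eq:h}.
Therefore $K\cap M_Q$ lies over the rectangles.
It follows that $M_Q$ contains $O(\mu^2)$ sites.
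A billiard path is reflected at most twice within one rectangle, so each arc of $K\cap M_Q$ passes through $O(\mu)$ sites.

Enlarge each block by $1$ within $\Pi$, and include its bubbles.
At most $O(P\mu)$ enlarged blocks meet $F$.
Among those contained in $M_0$, at least a quarter can be chosen pairwise disjoint.
The coloring of each chosen block is non-constant on its own enlargement and constant on the others.
These colorings are thus independent in the cohomology of $M_0\setminus K$,
and by \eqref{eq:h} only $O(P\mu)$ enlarged blocks lie in $M_0$.
We discard the sites of these two kinds of blocks, whose number is
\[
	O(k^2P\mu)=O(n\ell^5/\mu)=O(n/\ell).
\]

At each remaining site, both strands lie in a single $M_Q$.
We discard the $O(\mu^2)$ sites with $Q=Q_0^c$, and the sites on foreign arcs, whose number is
\[
	O(P\cdot(\mu/k)\cdot\mu)=O(n\ell/k)=O(n/\ell).
\]
For every other site $\sigma$, both threads meet the leaf $Q$, and we put $Q_\sigma=Q$.
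\end{proof}

\section{The minimum energy of woven knots}
\label{sec:lower}

\begin{thm}
\label{thm:lower}
We have $E[W_n]\ge4\pi n\ell-Cn\log\ell$.
\end{thm}

It suffices to consider a knot $K$ as in \S\ref{sec:locate}.
For each site $\sigma$ with an assigned leaf, let $\delta_\sigma$ be the side of $Q_\sigma$.
Choose points $\gamma(x_\sigma)$, $\gamma(y_\sigma)\in Q_\sigma$ in the interiors of its red and blue threads.
Each of these points divides its thread into two arcs.
Let $R_\sigma$ be the largest power of two not exceeding the length of the shortest of the four arcs.
The theorem will follow from Lemma \ref{lem:crossing} and the next lemma.

\begin{lem}
\label{lem:good}
Let $\lambda=\log N-19\log\ell$. All but $O(n/\ell)$ sites $\sigma$ have the following properties.
\begin{enumerate}
\item $\delta_\sigma\le R_\sigma$, and both $D(x_\sigma;\delta_\sigma,R_\sigma)$ and $D(y_\sigma;\delta_\sigma,R_\sigma)$ are at least $\lambda$.
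\item At least $\ell^5$ threads of length at least $R_\sigma$ meet $Q_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that $E(K)=O(N^2\ell)$.
Since the leaves have disjoint interiors, a ball of radius $2s$ meets $O(1)$ leaves of side at least $s$.
These leaves account for $O(\mu^2)$ sites. We use this fact repeatedly.

We first restrict the range of $R_\sigma$. Put $\Lambda=e^{\ell^3}$.
If two threads of length at least $\Lambda s$ meet a ball of radius $3s$, then the integral of $\abs{p-q}^{-2}$
over their product is at least
\[
	\int_0^{\Lambda s/2}\!\!\int_0^{\Lambda s/2}\frac{dt\,dt'}{(6s+t+t')^2}\ge c\ell^3 .
\]
More precisely, if $j$ such threads meet the ball, then for $s\le r\le\Lambda s/2$ they contain disjoint arcs
of length $r$ within distance $4r$ of its center.
By \eqref{eq:counterterm}, $e(r)\ge cj^2-\sqrt{2\pi}\,j$ for these $r$, and \eqref{eq:mellin} gives $j=O(N/\ell)$.
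Now fix a thread $V$ and a ball of radius $s$.
Consider the sites of $V$ whose chosen point on $V$ lies in the ball, and whose other thread has length at least $\Lambda s$.
Separating the cases $\delta_\sigma\ge s$ and $\delta_\sigma<s$, we see that there are $O(N/\ell)$ of them.

For every $V$, discard these sites for a ball of radius $s=\abs{V}$ containing $V$.
The lengths of the two threads of any remaining site then differ by a factor less than $\Lambda$.
Discard them also for the balls of radius $s=\abs{V}/\Lambda^2$ about the ends of $V$.
In total, $O(n/\ell)$ sites are lost.
For a remaining site, let the shortest of the four arcs terminate at the end $o$ of the thread $V$.
Then $\abs{V}/(2\Lambda^2)\le R_\sigma\le\abs{V}$.
Hence the triple $(V,o,R_\sigma)$ takes only $O(N\ell^3)$ values.

Fix such a triple $(V,o,R)$. Its sites have leaves meeting the ball of radius $2R$ about $o$.
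Discard the $O(\mu^2)$ of them with $\delta_\sigma>R$.
For the others, let $\hat Q_\sigma$ be the dyadic cube of side $R$ containing $Q_\sigma$;
there are $O(1)$ possibilities for it.
Sites with the same triple and the same $\hat Q$ have distinct other threads,
each of which has length at least $R$ in $3\hat Q$.
So there are at most $\theta(\hat Q)$ of them.
We may therefore discard all sites with $\theta(\hat Q_\sigma)\le N\ell^{-4}$, again losing $O(n/\ell)$ in total.
By Lemma \ref{lem:density}, the cubes $\hat Q$ that still occur satisfy
\[
	\sum\theta(\hat Q)\le CE(K)\ell^4/N=O(N\ell^5).
\]

If $\delta_\sigma<N^{-3}R_\sigma$, then (1) holds by \eqref{eq:depth}, because $3(1-2/\pi)>1$.
Otherwise, for given $\hat Q$ of side $R$, there are $O(\ell)$ possible values $\delta$ of $\delta_\sigma$.
Cut $K$ into arcs of length $R$ and at most one shorter arc. At most $\theta(\hat Q)+1$ of them meet $\hat Q$.
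On one of these arcs, consider the parameters $x_\sigma$, $y_\sigma$ of depth less than $\lambda$
with $\hat Q_\sigma=\hat Q$ and $\delta_\sigma=\delta$.
By Proposition \ref{prop:entropy}, a maximal $\delta$-separated subset of them has $O(e^\lambda)$ elements.
Each element is within distance $\delta$ of the parameters of only $O(\mu^2)$ such sites.
Thus the number of remaining sites violating (1) is
\[
	O(N\ell^5\cdot\ell\cdot e^\lambda\cdot\mu^2)=O(N^2/\ell).
\]

Finally, in each leaf discard the $\lceil\ell^{10}\rceil$ remaining sites with the largest $R_\sigma$,
or all of them if there are fewer.
As there are $O(n\ell^{-11})$ leaves, we lose $O(n/\ell)$ sites.
A site is determined by its two threads, so $\ell^{10}$ sites involve at least $\ell^5$ threads. This gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Call a site satisfying Lemma \ref{lem:good} \emph{active} at the scale $r$ if $\ell\delta_\sigma\le r\le R_\sigma/T$.
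The arcs $A_\sigma$ and $B_\sigma$ of length $2Tr$ centered at $x_\sigma$ and $y_\sigma$ then lie in the threads of $\sigma$,
and Lemma \ref{lem:crossing} applies to them.
Let $A$ and $B$ be the unions of the $A_\sigma$ and of the $B_\sigma$ over the active sites.
Then $\abs{A\cap B}=0$.
Different sites have different pairs of threads, so the products $A_\sigma\times B_\sigma$ do not overlap, and
\[
	\langle A,B\rangle_r\ge(\pi-C/\ell)\sum_{\sigma\text{ active}}\bigl(2-\beta(x_\sigma,r)^2-\beta(y_\sigma,r)^2\bigr).
\]

By property (2), each $p\in A\cup B$ has $\ell^5$ non-overlapping arcs of length $r$ within distance $(T+2)r$. Hence
\[
	\int_KG_r(\abs{p-q})\,dq\ge\ell^5e^{-(T+2)^2/2}/r\ge\ell^2/r .
\]
By \eqref{eq:counterterm}, it follows that $e(r)\ge(\ell^2-\sqrt{2\pi})\abs{A\cup B}/r$.
The last term of \eqref{eq:doubling} can therefore be absorbed, and we obtain
$(1+C\ell^{-2})\,e(r)\ge4\langle A,B\rangle_r$.

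We now integrate with respect to $dr/r$.
Restricting to the active scales decreases each depth by at most $\log(\ell T)$.
There are $n(1-O(1/\ell))$ s2ites with properties (1) and (2), and $2\log N=\ell+O(1)$. Consequently,
\[
	E(K)\ge(1-C/\ell)\cdot4\pi\cdot n\cdot2\bigl(\lambda-\log(\ell T)\bigr)\ge4\pi n\ell-Cn\log\ell .\qedhere
\]
\end{proof}

\begin{rem}
Since $W_n$ is prime, it has an energy minimizer by \cite{FHW},
and the two theorems show that its energy is $4\pi n\log n+O(n(\log\log n)^2)$.
Our argument does not determine the true order of the second term.
\end{rem}

\end{document}
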